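# The Tate intermediate value theorem with coefficients, and the Balmer spectrum for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balmer and Sanders proved that every specialization into a Thomason subset $Y$ of a Balmer spectrum passes through the support of the Tate ring $\mathbf t_Y(\mathbb 1)$. We strengthen this in two ways. In any category with an ∞-categorical model, the unit can be replaced by $MU$, or by the Lubin–Tate theory of the relevant height. In any category, the Tate support can be replaced by a subset defined by linear growth of nilpotence exponents. Both improvements are strict, and the second is optimal for commutative rings. As an application we determine the Balmer spectrum of finite $p$-local $G$-spectra for every compact Lie group $G$.

## 1. Introduction

Let $\mathcal T$ be a rigidly-compactly generated tensor-triangulated category with compact objects $\mathcal K$. For primes $x,y\in\operatorname{Spc}(\mathcal K)$, write $x\leadsto y$ if $y\in\overline{\{x\}}$, that is, if $y\subseteq x$. Put $\operatorname{gen}(y)=\{x : x\leadsto y\}$.

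A Thomason subset $Y$ determines a tt-ideal $\mathcal K_Y$, an idempotent triangle $e_Y\to\mathbb 1\to f_Y$, and the lax monoidal Tate functor
$$\mathbf t_Y(t)=f_Y\otimes[e_Y,t].$$
A *ring* means a monoid in $\mathcal T$. As in [BS], its support $\operatorname{Supp}$ is the image in $\operatorname{Spc}(\mathcal K)$ of its homological support. For a prime $y$, let $f_y$ be the idempotent ring of the localization $\mathcal T\to\mathcal T_y=\mathcal T/\operatorname{Loc}(y)$, and put $A_y=A\otimes f_y$.

### Previous results

The Tate Intermediate Value Theorem of Balmer and Sanders is the following.

**Theorem** [BS, Theorems 1.3 and 6.1]. *Let $x\notin Y$ and $y\in Y$. Then $x\leadsto y$ if and only if $x\leadsto z\leadsto y$ for some $z\in\operatorname{Supp}\mathbf t_Y(\mathbb 1)$. One can choose $z$ so that $z\leadsto y$ lifts to the spectrum of the completion along $Y$.*

To my knowledge this is the best general result on the location of the intermediate point. As noted in [BS, Remark 8.9], it gives no restriction when the Tate support is the whole complement of $Y$. This already happens for $G$-spectra with $G$ a finite $p$-group (Example 6.2).

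For $G$-spectra the state of knowledge is as follows.

* For finite $G$, the primes were found in [BS17]. The topology was found in [B+] for abelian groups and in [KL] for a class of 2-groups. The answer for all finite groups, predicted by Kuhn and Lloyd, was given in 2026 in [OAI] and by Burklund, Hausmann, Levy and Meier [BHLM].
* For compact Lie groups, Barthel, Greenlees and Hausmann [BGH] found the primes and reduced the topology to the inclusions between them. They determined the inclusions for abelian $G$, and for general $G$ away from finitely many primes $p$. The general case was left open.

### The main theorem

**Coefficients.** We say that $\mathcal T$ *has a model* if it is the homotopy category of a presentably symmetric monoidal stable ∞-category. Spectra then define objects of $\mathcal T$. Each prime $y$ has a *height* $0\le n\le\infty$ at some prime number $p$: a finite spectrum lies in $y$ exactly when it is $K(n)$-acyclic [HS]. Here $K(0)=H\mathbb Q$, $K(\infty)=H\mathbb F_p$, and $p$ is arbitrary if $n=0$.

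A spectrum is *evenly generated* if every map to it from a finite spectrum factors through a finite spectrum with only even cells. This holds for $MU$, and for every even Landweber exact theory [HoSt, §2].

**Definition 1.1.** A *coefficient ring at $y$* is either $A=\mathbb 1$ or, if $\mathcal T$ has a model, an evenly generated homotopy ring spectrum $A$ with $K(n)_*A\ne0$, where $n$ is the height of $y$.

Thus $MU$ is a coefficient ring at every point, and Lubin–Tate theory $E_n$ is one at every point of height $n$.

**Growth.** For $a\in\mathcal K$, let $\xi_a\colon w_a\to\mathbb 1$ be the fibre of the coevaluation $\mathbb 1\to a\otimes a^\vee$. For $m\geq1$ and $t\in\mathcal T$ put
$$a_m=\operatorname{cone}(\xi_a^{\otimes m}),\qquad \ell_a(t)=\inf\{k\ge0:\xi_a^{\otimes k}\otimes t=0\}\in\mathbb N\cup\{\infty\}.$$

**Definition 1.2.** For a ring $B$, let $\partial_Y(B)$ be the set of primes $P\notin Y$ with the following property. For all $a\in P$ and $b\in\mathcal K\smallsetminus P$ there is $c\in\mathcal K_Y$ with
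$$\limsup_{m\to\infty}\ \frac{\ell_a(b\otimes c_m\otimes B)}{m}>0 .$$

When $Y$ is closed, membership in $\operatorname{Supp}\mathbf t_Y(B)$ says only that these sequences are unbounded (Proposition 2.3).

**Theorem A.** *Let $Y$ be Thomason, let $x\notin Y$ and $y\in Y$, and let $A$ be a coefficient ring at $y$. Then*
$$\partial_Y(A_y)\subseteq\operatorname{Supp}\mathbf t_Y(A_y)\subseteq\operatorname{Supp}\mathbf t_Y(A)\cap\operatorname{gen}(y)\subseteq\operatorname{Supp}\mathbf t_Y(\mathbb 1)\cap\operatorname{gen}(y),\tag{1}$$
*and*
$$x\leadsto y\iff x\leadsto z\ \text{ for some } z\in\partial_Y(A_y).$$
*One can choose a single $z$ that works for all $A$ and for which $z\leadsto y$ lifts to the spectrum of the completion along $Y$.*

Balmer and Sanders place $z$ in the largest set of (1), and Theorem A places it in the smallest. In particular, **in any category with a model, every specialization into $Y$ passes through $\operatorname{Supp}\mathbf t_Y(MU)$, and every specialization to a point of $Y$ of height $0<n<\infty$ passes through $\operatorname{Supp}\mathbf t_Y(E_n)$.** No noetherian, connectivity or telescope hypothesis is needed.

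The growth condition is a strict improvement already for $A=\mathbb 1$ (Example 5.2). So is the passage from $\mathbb 1$ to $MU$ (Example 6.2). Some condition on $A$ beyond its support is necessary: in $D(\mathbb Z_{(p)})$ the ring $\mathbb F_p\times\mathbb Q$ has full support, but its Tate construction at the closed point is zero.

### Application

Fix $p$ and a compact Lie group $G$. Subgroups are closed. The primes of the category of finite $p$-local $G$-spectra are
$$x_G(H,n)=\{X:K(n)_*\Phi^HX=0\},\qquad 0\le n\le\infty,$$
with $H$ taken up to conjugacy [BGH, Theorem 1.1]. In the notation of [BGH] this prime is $P_G(H,n+1)$. The *type function* of $X$ sends $H$ to the chromatic type of $\Phi^HX$. Give $\operatorname{Sub}(G)/G$ the topology induced by the Hausdorff metric.

**Theorem B.** *Let $G$ be any compact Lie group.*

(a) *For $n<\infty$, we have $x_G(H,m)\leadsto x_G(K,n)$ if and only if there is a chain*
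$$K=L_0\trianglelefteq L_1\trianglelefteq\dots\trianglelefteq L_r$$
*with $L_r$ conjugate to $H$, in which each $L_i/L_{i-1}$ is a circle or a finite cyclic $p$-group, and at most $n-m$ of these quotients are finite.*

(b) *A function $\tau\colon\operatorname{Sub}(G)/G\to\mathbb N\cup\{\infty\}$ is the type function of a finite $p$-local $G$-spectrum if and only if it is locally constant and, for all $K\trianglelefteq L\le G$,*
$$\tau(K)\le\tau(L)\ \text{ if $L/K$ is a circle},\qquad \tau(K)\le\tau(L)+1\ \text{ if $L/K$ is a cyclic $p$-group}.$$

Part (b) lists the supports of all finite $G$-spectra, so it determines the Balmer spectrum as a topological space. For finite $G$ it recovers the theorem of [OAI] and [BHLM, Theorem 1.3]. Our proof uses neither paper.

### Sources of the ideas

The numbers $\ell_a$ are the nilpotence exponents of [MNN17], applied to the maps $\xi_a$ of [Ba10]. The case $A=\mathbb 1$ of Proposition 3.2 is the key argument of [BS].

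For general $A$ we apply Jeff Smith's idempotents [Ra, Appendix C] to modules over Burklund's $\mathbb E_n$-quotients [Bu]. Kuhn and Lloyd [KL] earlier used these idempotents to separate equivariant primes.

Burklund's quotients also appear in [BHLM]. That paper relies on forthcoming work of Burklund on descent for periodic self-maps along $\mathbb S\to MU$. This is close in spirit to the case $A=MU$ of Proposition 3.2, and is not used here.

The flag manifold argument in §6 goes back to Quillen and to Hopkins–Kuhn–Ravenel; see [MNN19].

## 2. Exponents and Tate supports

**Lemma 2.1.** *Let $a,c\in\mathcal K$ and $t\in\mathcal T$.*

(a) *We have $\ell_a(a)\le1$. The function $\ell_a$ is subadditive in exact triangles. It does not increase on passing to a retract, tensoring with an object, or applying a functor $[s,-]$. For a tt-functor $F$ we have $\ell_{Fa}(Ft)\le\ell_a(t)$.*

(b) *$\ell_a(c_m\otimes t)\le m\,\ell_a(c\otimes t)$.*

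(c) *If $\ell_c(t)\le m$, then $t$ is a retract of $c_m\otimes t$, and $\ell_a(t)\le m\,\ell_a(c)$.*

(d) *For compact $t$, $\ell_a(t)<\infty$ if and only if $t$ lies in the tt-ideal $\langle a\rangle$. Also $\langle a_m\rangle=\langle a\rangle$.*

(e) *For $d\in\mathcal K_Y$ we have $\ell_a(d\otimes t)\le\ell_a([e_Y,t])$. If $Y=\operatorname{supp}(c)$, then*
$$\ell_a([e_Y,t])\le2\sup_m\ell_a(c_m\otimes t).$$

*Proof.* (a) The map $a\to a\otimes a^\vee\otimes a$ is split injective, so $\xi_a\otimes a=0$. Let $t'\to t\to t''$ be exact. If $\xi_a^{\otimes k}\otimes t''=0$, then $\xi_a^{\otimes k}\otimes t$ factors through $t'$. This gives subadditivity. The other claims are immediate, since $[s,-]$ commutes with tensoring by dualizable objects.

(b) By the octahedral axiom, $c_m$ is an iterated extension of the $m$ objects $w_c^{\otimes i}\otimes c\otimes c^\vee$, $0\le i<m$.

(c) The object $c_m\otimes t$ is the cone of a zero map to $t$. Now apply (b).

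(d) This follows from (a)–(c).

(e) The first claim holds because $d\otimes t\cong d\otimes[e_Y,t]$.

For the second, dualize the tower $\cdots\to c_2\to c_1$ under $\mathbb 1$. The object $\operatorname{hocolim}c_m^\vee$ lies in $\operatorname{Loc}(\mathcal K_Y)$. Its map to $\mathbb 1$ induces an isomorphism on $\operatorname{Hom}(d,-)$ for each $d\in\mathcal K_Y$, because $\xi_c$ is nilpotent on $d$. So this object is $e_Y$, and there is an exact triangle
$$[e_Y,t]\to\prod_m(c_m\otimes t)\to\prod_m(c_m\otimes t).$$
Tensoring by a dualizable object commutes with products, so subadditivity gives the bound. ∎

The next proof follows that of [BS, Theorem 2.20].

**Lemma 2.2.** *Let $B$ be a ring and $P$ a prime. Then $P\notin\operatorname{Supp}(B)$ if and only if $\ell_a(b\otimes B)<\infty$ for some $a\in P$ and $b\in\mathcal K\smallsetminus P$.*

*Proof.* The restricted Yoneda functor $h\colon\mathcal T\to\operatorname{Mod}\text{-}\mathcal K$ is monoidal and takes flat values. So do the homological residue functors $h_{\mathcal B}$. For a ring, $P\in\operatorname{Supp}(B)$ means that $h_{\mathcal B}(B)\ne0$ for some homological prime $\mathcal B$ over $P$. In that case $\mathbb 1\to h_{\mathcal B}(B)$ is a monomorphism [Ba20b, Proposition 3.5].

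Suppose such a $\mathcal B$ exists, and let $a\in P$. Then $h_{\mathcal B}(\xi_a)$ is invertible. So $\ell_a(b\otimes B)<\infty$ forces $h_{\mathcal B}(b)\otimes h_{\mathcal B}(B)=0$. Hence $h_{\mathcal B}(b)=0$, that is, $b\in P$.

Conversely, suppose that no pair $(a,b)$ as in the statement exists. We claim that $b\otimes B_P\ne0$ for all $b\notin P$. Otherwise the ring $B'=b\otimes b^\vee\otimes B$ lies in $\operatorname{Loc}(P)$, so its unit $\eta$ factors through some $a\in P$. Then $\eta\circ\xi_a=0$, and so $\xi_a\otimes B'=0$. As $b\otimes B$ is a retract of $b\otimes B'$, we get $\ell_a(b\otimes B)\le1$, a contradiction.

Therefore the Serre $\otimes$-ideal
$$\mathcal I=\{M\in\operatorname{mod}\text{-}\mathcal K: M\otimes h(B_P)=0\}$$
contains $h(P)$ and misses $h(\mathcal K\smallsetminus P)$. By [Ba20a, Lemma 3.8], it lies in a homological prime $\mathcal B$ that also misses $h(\mathcal K\smallsetminus P)$. This $\mathcal B$ lies over $P$.

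The kernel of $\mathbb 1\to h(B_P)$ is killed by tensoring with the flat ring $h(B_P)$. It is the union of its finitely presented subobjects, and these lie in $\mathcal I\subseteq\mathcal B$. Hence $\mathbb 1\to h_{\mathcal B}(B_P)$ is a monomorphism, and $h_{\mathcal B}(B)\ne0$. ∎

**Proposition 2.3.** *For every ring $B$ we have $\partial_Y(B)\subseteq\operatorname{Supp}\mathbf t_Y(B)$. Suppose moreover that $Y=\operatorname{supp}(c)$ and $P\notin Y$, and consider the sequences*
$$m\mapsto\ell_a(b\otimes c_m\otimes B),\qquad a\in P,\ b\notin P.$$
*Then $P\in\operatorname{Supp}\mathbf t_Y(B)$ if and only if none of them is bounded, and $P\in\partial_Y(B)$ if and only if none of them is $o(m)$.*

*Proof.* We have $\operatorname{Supp}\mathbf t_Y(B)=\operatorname{Supp}([e_Y,B])\smallsetminus Y$; see the proof of [BS, Corollary 4.7]. Also $b\otimes[e_Y,B]\cong[e_Y,b\otimes B]$. The inclusion and the first equivalence now follow from Lemmas 2.2 and 2.1(e).

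For the second equivalence, let $c'\in\mathcal K_Y$ and choose $l\ge1$ with $\ell_c(c')\le l$. By Lemma 2.1(b),(c), the object $c'_m$ is a retract of $c_{lm}\otimes c'_m$. So if a sequence is $o(m)$ for $c$, it is $o(m)$ for $c'$. ∎

When $c=a$ there is no growth rate between bounded and linear.

**Lemma 2.4.** *Let $Z=\operatorname{supp}(a)$ and $t\in\mathcal T$. If $\mathbf t_Z(t)\ne0$, then $\ell_a(a_m\otimes t)=m$ for all $m\geq 1$.*

*Proof.* Write $\xi^k=\xi_a^{\otimes k}$. Lemma 2.1 gives $\ell_a(a_m\otimes t)\le m$. Suppose that $\xi^j\otimes a_m\otimes t=0$ with $j<m$. Then the composite $w_a^{\otimes j}\otimes t\to t\to a_m\otimes t$ is zero, so $\xi^j\otimes t$ factors through $\xi^m\otimes t$.

Tensoring with $\xi^i$ shows that $\xi^{i+j}\otimes t$ factors through $\xi^{i+m}\otimes t$ for every $i\ge 0$. By iteration, $\xi^j\otimes t$ factors through $\xi^k\otimes t$ for every $k$. Since $\xi^k\otimes a_k=0$, we get $\ell_a(a_k\otimes t)\le j$ for all $k$.

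By Lemma 2.1(e), $\ell_a([e_Z,t])\le2j$. But $\xi_a\otimes f_Z$ is invertible, so $f_Z\otimes[e_Z,t]=0$. ∎

## 3. Coefficient rings do not create splittings

### Smith's functors

Fix $p$ and $r\ge1$. Consider the partition
$$\lambda=\big((p-1)r,\ (p-1)(r-1),\ \dots,\ p-1\big),\qquad d=|\lambda|.$$
A box of leg length $l$ has arm length between $(p-1)l$ and $(p-1)(l+1)-1$. Its hook length therefore lies between $pl+1$ and $pl+p-1$, and is prime to $p$. So the Young symmetrizer divided by the product of the hook lengths is an idempotent $\epsilon\in\mathbb Z_{(p)}[\Sigma_d]$.

In any idempotent-complete $\mathbb Z_{(p)}$-linear symmetric monoidal category, put
$$\Lambda_r(M)=\epsilon\,M^{\otimes d}.$$
This is a functor, so it preserves retracts. It commutes with additive symmetric monoidal functors.

The module $\Lambda_r(\mathbb Z_{(p)}^k)$ is free, and its rationalization is the Schur module $S_\lambda(\mathbb Q^k)$. As $\lambda$ has $r$ rows,
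$$\Lambda_r(\mathbb Z_{(p)}^k)\ne0\iff k\ge r.\tag{2}$$

**Lemma 3.1.** *Let $F$ be a finite $p$-local spectrum with $r$ cells, all even. Let $\iota\colon\mathbb S_{(p)}\to F$ be nonzero in $K(n)$-homology, with cofibre $\bar F$. Then $\Lambda_r(F)$ has type $0$, and $K(n)_*\Lambda_r(\bar F)=0$.*

*Proof.* The rational homology of $F$ is even and has dimension $r$. The Künneth isomorphism and (2) give the first claim.

Let $E$ be $E_n$ if $0<n<\infty$. If $n=0$ or $\infty$, let $E$ be 2-periodic rational or mod $p$ homology. Then $E$ is a homotopy commutative even periodic ring spectrum, and $E_0$ is local with maximal ideal $\mathfrak m$. The residue theory $E/\mathfrak m$ is a sum of suspensions of $K(n)$.

The module $E_*F$ is free on $r$ generators of degree $0$, and $(E/\mathfrak m)_0F=E_0F/\mathfrak m$. So $E_0(\iota)$ is nonzero modulo $\mathfrak m$, and hence is split injective. Thus $E_*\bar F$ is free on $r-1$ generators of degree $0$. The Künneth isomorphism gives
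$$E_*\Lambda_r(\bar F)\cong E_*\otimes\Lambda_r(\mathbb Z_{(p)}^{r-1})=0 .$$
An $E$-acyclic spectrum is $K(n)$-acyclic. ∎

### The key proposition

We use two facts from higher algebra.

* **Burklund's theorem** [Bu, Theorem 1.5]. Let $v\colon I\to\mathbb 1$ be a map in a stably symmetric monoidal ∞-category whose cofibre admits a right unital multiplication. Then the cofibre of $v^{\otimes(k+1)}$ admits an $\mathbb E_k$-algebra structure. Since $a\otimes a^\vee$ is a ring, $a_5$ is an $\mathbb E_4$-algebra for each $a\in\mathcal K$.
* **Modules** [Lu, §§4.8.5, 5.1]. Modules over an $\mathbb E_4$-algebra form a presentably $\mathbb E_3$-monoidal ∞-category, and base change along $\mathbb E_4$-algebra maps is $\mathbb E_3$-monoidal. On homotopy categories these structures are symmetric monoidal.

**Proposition 3.2.** *Suppose that $y=(0)$ is a prime of $\mathcal K$, and let $A$ be a coefficient ring at $y$. Let $a,b\in\mathcal K$ with $a\ne0$, and put $Z=\operatorname{supp}(a)$. If $\mathbf t_Z(b\otimes A)=0$, then $\operatorname{supp}(b)\subseteq Z$.*

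*Proof.* For any $t$, the composite $e_Z\otimes t\to t\to[e_Z,t]$ has cone $\mathbf t_Z(t)$. So if $\mathbf t_Z(t)=0$, then $t\to f_Z\otimes t$ has a section.

If $A=\mathbb 1$, this shows that $f_Z\otimes b$ is compact. Its tensor product with $a\ne0$ vanishes. As $(0)$ is prime, $f_Z\otimes b=0$, which is the claim.

Now let $\mathcal T$ have a model, let $y$ have height $n$ at $p$, and let $A$ be evenly generated with $K(n)_*A\ne0$. A finite $K(n)$-acyclic spectrum is zero in $\mathcal T$. In particular $\mathcal T$ is $\mathbb Z_{(p)}$-linear, so we may regard all spectra as $p$-local.

**Step 1: a finite form of the splitting.** Put $R=b_5$ and $R'=a_5$. These are compact $\mathbb E_4$-algebras with supports $\operatorname{supp}(b)$ and $Z$. The idempotent ring $f=f_Z$ is an $\mathbb E_\infty$-algebra. Write $\eta$ for unit maps.

We have $b\otimes\mathbf t_Z(A)\cong\mathbf t_Z(b\otimes A)=0$ and $R\in\langle b\rangle$, so $\mathbf t_Z(R\otimes A)=0$. Choose a section $\rho$ of $R\otimes A\to f\otimes R\otimes A$, and set
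$$s_A=\rho\circ(\eta_f\otimes\eta_R\otimes\eta_A)\colon\mathbb 1\to R\otimes A .$$
Then $\eta_{R'}\otimes s_A=0$, because $R'\otimes f=0$. Also $\eta_f\otimes s_A=\eta_f\otimes\eta_R\otimes\eta_A$, because $\rho$ is a section.

Write $A$ as a filtered colimit of finite spectra under the sphere. Since $\mathbb 1$ is compact, the map $s_A$ and these two equations descend to a finite stage. The map from that stage to $A$ factors through a finite spectrum $F$ with only even cells. We obtain a map of spectra $\iota\colon\mathbb S\to F$ through which $\eta_A$ factors, and a map $s\colon\mathbb 1\to R\otimes F$ in $\mathcal T$, with
$$\eta_{R'}\otimes s=0,\qquad \eta_f\otimes s=\eta_f\otimes\eta_R\otimes\iota.\tag{3}$$
The unit of the nonzero ring $K(n)_*A$ is nonzero, so $K(n)_*(\iota)\ne0$. Let $\bar F$ and $\Lambda=\Lambda_r$ be as in Lemma 3.1.

**Step 2: a compact object.** In the homotopy category of $R$-modules, let $M$ be the cofibre of the map $R\to R\otimes F$ adjoint to $\eta_R\otimes\iota-s$. Put $Q=\Lambda(M)$, with tensor powers formed over $R$. Both $M$ and $Q$ lie in the thick subcategory generated by $R$. So the underlying object of $Q$ is compact in $\mathcal T$.

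**Step 3: base change to $R\otimes R'$.** By the first equation of (3), $M$ becomes the free module $(R\otimes R')\otimes\bar F$. Since $\Lambda$ commutes with base change,
$$Q\otimes R'\cong R\otimes R'\otimes\Lambda(\bar F).$$
This is zero by Lemma 3.1. The objects $Q$ and $R'\ne0$ are compact and $(0)$ is prime. Hence $Q=0$.

**Step 4: base change to $R\otimes f$.** By the second equation of (3), $M$ becomes the cofibre of a zero map. It therefore has $(R\otimes f)\otimes F$ as a retract. So $R\otimes f\otimes\Lambda(F)$ is a retract of $Q\otimes f=0$.

By Lemma 3.1 and the thick subcategory theorem [HS], the thick subcategory generated by $\Lambda(F)$ contains $\mathbb S_{(p)}$. Hence $R\otimes f=0$, that is, $\operatorname{supp}(b)=\operatorname{supp}(R)\subseteq Z$. ∎

## 4. Proof of Theorem A

**The inclusions (1).** The first is Proposition 2.3. A ring map $B\to B'$ gives $\operatorname{Supp}(B')\subseteq\operatorname{Supp}(B)$ [BS, Remark 2.14]. Apply this to
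$$\mathbf t_Y(\mathbb 1)\to\mathbf t_Y(A)\to\mathbf t_Y(A_y).$$
If $P\notin\operatorname{gen}(y)$, choose $b\in y\smallsetminus P$. Then $b\otimes\mathbf t_Y(A_y)\cong\mathbf t_Y(b\otimes A_y)=0$. So $P\notin\operatorname{Supp}\mathbf t_Y(A_y)$ by Lemma 2.2. This proves (1), and with it the implication "$\Leftarrow$".

**The choice of $z$.** Suppose that $x\leadsto y$. Let $\mathcal J$ be the tt-ideal generated by $y$ and $\mathcal K_Y$. The primes containing $\mathcal J$ are the points of $\operatorname{gen}(y)\smallsetminus Y$, and $x$ is one of them. By Zorn's lemma there is a prime $z\subseteq x$ minimal over $\mathcal J$. This choice does not involve $A$.

Apply [BS, Theorem 6.1] to $z\leadsto y$. The intermediate point it gives equals $z$, by minimality. So $z\leadsto y$ lifts to the completion.

We also need the following consequence of minimality:
$$\text{for each }a\in z\text{ there is }b'\notin z\text{ with }a\otimes b'\in\mathcal J.\tag{4}$$
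Suppose (4) fails for $a$. All tt-ideals of the rigid category $\mathcal K$ are radical, so the multiplicative class $\{a^{\otimes i}\otimes b': i\ge0,\ b'\notin z\}$ misses $\mathcal J$. By [Ba05, Lemma 2.2] it misses some prime containing $\mathcal J$. That prime is strictly contained in $z$, a contradiction.

**Proof that $z\in\partial_Y(A_y)$.** Let $a\in z$ and $b\notin z$. By Lemma 2.1(a),(c), adding a summand to $a$ or a tensor factor to $b$ can only lower the numbers $\ell_a(b\otimes -)$. We make two such replacements.

First, since $y\in Y$, some object of $\mathcal K_Y\subseteq z$ is not in $y$. Adding it to $a$, we may assume $a\notin y$. Second, by (4), we may assume $a\otimes b\in\mathcal J$. Then $a\otimes b\in\langle c\oplus d\rangle$ for some $c\in\mathcal K_Y$ and $d\in y$.

Now work in $\mathcal T_y$. There $(0)$ is prime, and $A$ is a coefficient ring at $(0)$. We have $a\ne0$ and $a\otimes b\in\langle c\rangle$. The point $z\in\operatorname{gen}(y)$ lies in $\operatorname{supp}(b)$ and not in $Z=\operatorname{supp}(a)$. Proposition 3.2 gives $\mathbf t_Z(b\otimes A)\ne0$, and Lemma 2.4 gives
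$$\ell_a(a_m\otimes b\otimes A)=m\qquad(m\ge1).$$

Choose $l\ge1$ with $\ell_c(a\otimes b)\le l$. By Lemma 2.1(b),(c), the object $a_m\otimes b$ is a retract of $c_{lm}\otimes a_m\otimes b$. Therefore
$$\ell_a(b\otimes c_{lm}\otimes A)\ge m\qquad\text{in }\mathcal T_y .$$
The tt-functor $\mathcal T\to\mathcal T_y$ sends $A_y$ to $A$. So $\ell_a(b\otimes c_{lm}\otimes A_y)\ge m$ in $\mathcal T$, and the limit superior in Definition 1.2 is at least $1/l$. ∎

## 5. Optimality for commutative rings

By Lemma 2.1(a) we have $\partial_Y(A_y)\subseteq\partial_Y(\mathbb 1)$. So every specialization into $Y$ passes through $\partial_Y(\mathbb 1)$. We identify this set for $\mathcal T=D(R)$, where $\operatorname{Spc}(\mathcal K)=\operatorname{Spec}(R)$.

**Proposition 5.1.** *Let $I$ be a finitely generated ideal of a commutative ring $R$, and let $Y=V(I)$. Let $\mathcal A$ be the set of kernels of maps $R\to\mathcal O$ to rank one valuation rings with $0\ne I\mathcal O\ne\mathcal O$. Then $\partial_Y(\mathbb 1)$ is the closure of $\mathcal A$ in the constructible topology.*

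*Proof.* Let $c$ be the Koszul complex on generators of $I$. We use the criterion of Proposition 2.3.

The complement of $\partial_Y(\mathbb 1)$ is the union of $Y$ and of sets of the form $\operatorname{supp}(b)\smallsetminus\operatorname{supp}(a)$. So $\partial_Y(\mathbb 1)$ is closed in the constructible topology.

Let $R\to\mathcal O$ be as in the statement. The space $\operatorname{Spec}(\mathcal O)$ has two points, so its generic point lies in $\partial_{V(I\mathcal O)}(\mathbb 1)$ by Theorem A. Base change does not increase exponents. Hence the kernel of $R\to\mathcal O$ lies in $\partial_Y(\mathbb 1)$. This proves one inclusion.

Conversely, let $\mathfrak p\notin Y$ lie outside the closure of $\mathcal A$. Choose a finitely generated ideal $J$ and an element $g\in I$ such that $V(J)\cap D(g)$ contains $\mathfrak p$ and misses $\mathcal A$. Give $R/J$ the seminorm $\|u\|=2^{-\operatorname{ord}_I(u)}$.

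A bounded multiplicative seminorm on $R/J$ is non-archimedean, is at most $1$ everywhere, and is at most $1/2$ on $I$. If it were nonzero on $g$, its valuation ring would give a point of $\mathcal A\cap V(J)\cap D(g)$. So all these seminorms vanish on $g$.

The spectral radius of an element of a Banach ring is its maximum over the bounded multiplicative seminorms [Be, Theorem 1.3.1]. Applied to the completion of $R/J$, this gives $\|g^k\|^{1/k}\to0$. (The conclusion is trivial if the completion is zero.) Thus $g^{k(m)}\in I^m+J$ for some function $k(m)=o(m)$.

Let $a=\operatorname{cone}(g)$, and let $b$ be the Koszul complex on generators of $J$. Then $\mathfrak p\in\operatorname{supp}(b)\smallsetminus\operatorname{supp}(a)$. The ideal $J$ annihilates $b$ and $I^m$ annihilates $c_m$, so $g^{k(m)}$ annihilates $b\otimes c_m$. Since $\xi_a\otimes a=0$, the map $\xi_a$ factors through $g\colon\mathbb 1\to\mathbb 1$. Hence $\ell_a(b\otimes c_m)\le k(m)$, and $\mathfrak p\notin\partial_Y(\mathbb 1)$. ∎

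This gives optimality in a precise sense. Consider rules assigning to each pair $(R,I)$ a proconstructible set $S(R,I)\subseteq\operatorname{Spec}(R)\smallsetminus V(I)$ such that:

* each ring map $R\to R'$ sends $S(R',IR')$ into $S(R,I)$;
* every specialization from outside $V(I)$ into $V(I)$ passes through $S(R,I)$.

Any such rule contains $\mathcal A$. So $\partial_{V(I)}(\mathbb 1)$ is the smallest one.

**Example 5.2.** Let $k$ be a field. Let $R\subset k[t^{\pm1},u]$ be the subring spanned by the monomials $t^iu^j$ with $j\ge0$ and $i\ge-j^2$. Let $Y=V(t)$.

The element $t$ is regular and $\bigcap_m t^mR=0$. So $R$ embeds in $[e_Y,\mathbb 1]=\lim_m R/t^m$, and the generic point lies in $\operatorname{Supp}\mathbf t_Y(\mathbb 1)$.

On the other hand, $u^j\in t^{j^2}R$ for all $j$. So every real valuation that is nonnegative on $R$ and positive on $t$ is infinite on $u$. By Proposition 5.1, $\partial_Y(\mathbb 1)\subseteq V(u)$, which does not contain the generic point.

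## 6. Compact Lie groups

Let $\mathcal T$ be the category of $p$-local genuine $G$-spectra. Ordinary spectra are regarded as $G$-spectra by inflation. We use three results of [BGH].

**(F1)** [BGH, Proposition 6.4]. If $x_G(H,m)\leadsto x_G(K,n)$, then $x_H(H,m)\leadsto x_H(K',n)$ for some $G$-conjugate $K'\le H$ of $K$.

**(F2)** [BGH, Theorem 1.4]. For abelian $W$, we have $x_W(W,k)\leadsto x_W(1,n)$ if and only if $\pi_0W$ is a $p$-group and $k+\operatorname{rk}_p\pi_0W\le n$.

**(F3)** [BGH, Theorem 1.3]. A function $\tau$ is a type function if and only if it is locally constant and there is no specialization
$$x_G(H,\tau(H))\leadsto x_G(K,\tau(K)-1)$$
with $\tau(H)<\infty$ and $\tau(K)>0$. Here $\infty-1=\infty$.

### The Tate support with $MU$ coefficients

**Proposition 6.1.** *Let $K\le G$, with normalizer $N$ and Weyl group $W=N/K$. Let $Y=\operatorname{supp}(G/K_+)$ and $y=x_G(K,n)$. If $x_G(J,j)\in\operatorname{Supp}\mathbf t_Y(MU_y)$, then $J$ is conjugate to a subgroup of $N$ with abelian image in $W$. If $K=1$, the same holds for $\mathbf t_Y(MU)$.*

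*Proof.* Let $\mathrm{Fl}$ be the manifold of complete flags in a faithful unitary representation of $W$. Put $a=(G\times_N\mathrm{Fl})_+$, a finite $G$-spectrum. If $x_G(J,j)\in\operatorname{supp}(a)$, then a conjugate of $J$ lies in $N$ and fixes a flag, so it has abelian image in $W$. By Lemma 2.2, it suffices to prove $\ell_a(\mathbf t_Y(MU_y))\le1$.

The map $\mathrm{Fl}_{hW}\to BW$ is a flag bundle. Suitable monomials $1=\gamma_1,\dots,\gamma_q$ in the Chern classes of its tautological line bundles restrict to an $MU^*$-basis of $MU^*(\mathrm{Fl})$. They define an equivalence of spectra with $W$-action
$$\bigoplus_i\Sigma^{-|\gamma_i|}MU\simeq MU\otimes(\mathrm{Fl}_+)^\vee .$$
The functor $EW_+\otimes-$ depends only on the underlying spectrum with $W$-action. So $EW_+\otimes MU$ is a retract of $EW_+\otimes MU\otimes(\mathrm{Fl}_+)^\vee$ in genuine $W$-spectra. Inflate this retraction to $N$.

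The graph of the $N$-map $\mathrm{Fl}\to G\times_N\mathrm{Fl}$ makes $\mathrm{Fl}_+$ a retract of $\mathrm{Fl}_+\otimes\operatorname{Res}_Na$. Also $(\mathrm{Fl}_+)^\vee$ is a retract of a tensor multiple of $\mathrm{Fl}_+$. Therefore $\operatorname{Res}_N(\xi_a)\otimes EW_+\otimes MU=0$. Inducing to $G$ and using the projection formula, we get
$$\xi_a\otimes e'\otimes MU=0,\qquad e'=(G\times_NEW)_+.\tag{5}$$

We claim that $e'\to\mathbb 1$ becomes an equivalence after tensoring with $e_Y\otimes f_y$. It suffices to check this on each $\Phi^J$.

* If $J$ is not subconjugate to $K$, then $\Phi^Je_Y=0$.
* If $J$ is conjugate to a proper subgroup of $K$, then $G/J_+\in y$. So $G/J_+\otimes f_y=0$, and $\Phi^Jf_y=0$.
* If $J$ is conjugate to $K$, we may take $J=K$. Then $(G\times_NEW)^K=EW$ is contractible.

The claim and (5) give $\ell_a(e_Y\otimes MU_y)\le1$. Since $[e_Y,t]\cong[e_Y,e_Y\otimes t]$, Lemma 2.1(a) gives $\ell_a(\mathbf t_Y(MU_y))\le1$.

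If $K=1$, the second case does not occur, and $f_y$ can be omitted throughout. ∎

**Example 6.2.** Let $G$ be a finite $p$-group and $Y=\operatorname{supp}(G_+)$. By the Segal conjecture [Ca], the map $\mathbb 1\to[EG_+,\mathbb 1]$ is a $p$-adic equivalence. So there is a ring map from $[e_Y,\mathbb 1]$ to $\mathbb 1^\wedge_p$. The equivariant stable stems are finitely generated, so $\mathbb 1^\wedge_p$ is the inflation of $\mathbb S_p^\wedge$, which has full support.

Thus $\operatorname{Supp}\mathbf t_Y(\mathbb 1)$ is the whole complement of $Y$, and the condition $z\in\operatorname{Supp}\mathbf t_Y(\mathbb 1)$ always allows $z=x$. By contrast, $\operatorname{Supp}\mathbf t_Y(MU)$ contains only points $x_G(J,j)$ with $J$ abelian.

### Factoring specializations

**Lemma 6.3.** *Suppose that $x=x_G(H,m)\leadsto x_G(K,n)$ and that $H$ is not conjugate to $K$. Then there are $K\trianglelefteq L\le G$ and $k$ with $x\leadsto x_G(L,k)$, such that $L/K$ is nontrivial and abelian, $\pi_0(L/K)$ is a $p$-group, and*
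$$k+\operatorname{rk}_p\pi_0(L/K)\le n.$$

*Proof.* Consider the subgroups $L$, not conjugate to $K$, such that
$$x\leadsto x_G(L,k)\leadsto x_G(K,n)$$
for some $k$. The group $H$ is one. Closed subgroups satisfy the descending chain condition, so we can choose a minimal such $L$. By (F1), after conjugating $L$, we have $K\lneq L$ and $x_L(L,k)\leadsto x_L(K,n)$.

Apply Theorem A in $L$-spectra, with $Y=\operatorname{supp}(L/K_+)$, $y=x_L(K,n)$ and $A=MU$. The point $x_L(L,k)$ is not in $Y$. We obtain
$$x_L(L,k)\leadsto x_L(J,j)\leadsto x_L(K,n),\qquad x_L(J,j)\in\operatorname{Supp}\mathbf t_Y(MU_y).$$

By (F1), $J$ contains an $L$-conjugate of $K$. The containment is proper because $x_L(J,j)\notin Y$. Comparing dimensions and numbers of components shows that $J$ is not $G$-conjugate to $K$.

The map on spectra induced by restriction gives $x\leadsto x_G(J,j)\leadsto x_G(K,n)$. So $J=L$ by minimality. Proposition 6.1, applied to the group $L$, now shows that $K$ is normal in $L$ and that $W=L/K$ is abelian.

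The map on spectra induced by inflation from $W$ to $L$ sends $x_L(L,k)\leadsto x_L(K,n)$ to $x_W(W,k)\leadsto x_W(1,n)$. The remaining claims follow from (F2). ∎

### Proof of Theorem B

**(a)** Let $K\trianglelefteq L\le G$. Restriction to $L$ followed by geometric $K$-fixed points is a tt-functor to $L/K$-spectra. On Balmer spectra it sends $x_{L/K}(J/K,j)$ to $x_G(J,j)$. So (F2) gives
$$x_G(L,j)\leadsto x_G(K,j)\quad\text{if $L/K$ is a circle},$$
$$x_G(L,j)\leadsto x_G(K,j+1)\quad\text{if $L/K$ is a cyclic $p$-group}.$$
Also $x_G(K,j)\leadsto x_G(K,j')$ exactly when $j\le j'$, by the nonequivariant case. Hence a chain as in the statement gives the specialization.

Conversely, let $x=x_G(H,m)\leadsto x_G(K,n)$ with $n<\infty$. Put $(K_0,n_0)=(K,n)$. As long as $K_i$ is not conjugate to $H$, apply Lemma 6.3 to $x\leadsto x_G(K_i,n_i)$ to obtain $(K_{i+1},n_{i+1})$. Then
$$n_{i+1}+\operatorname{rk}_p\pi_0(K_{i+1}/K_i)\le n_i .$$
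The integer $n_i-\dim K_i$ strictly decreases and is at least $-\dim G$. So the process stops at some $K_s$ conjugate to $H$, and then $m\le n_s$. Summing gives
$$\sum_{i<s}\operatorname{rk}_p\pi_0(K_{i+1}/K_i)\le n-m .$$
Each $K_{i+1}/K_i$ is a product of circles and of $\operatorname{rk}_p\pi_0(K_{i+1}/K_i)$ cyclic $p$-groups. Refining the chain accordingly proves (a).

**(b)** A type function is locally constant by (F3), and it satisfies the inequalities by (a).

Conversely, let $\tau$ be locally constant and satisfy the inequalities. By (F3), we must rule out a specialization
$$x=x_G(H,\tau(H))\leadsto x_G(K,\tau(K)-1),\qquad\tau(H)<\infty .$$

If $\tau(K)<\infty$, part (a) gives a chain from $K$ to a conjugate of $H$ with at most $\tau(K)-1-\tau(H)$ finite quotients. The inequalities along this chain give $\tau(K)\le\tau(K)-1$, which is absurd.

If $\tau(K)=\infty$, let $\mathcal S$ be the set of subgroups $L$ with $\tau(L)=\infty$ and $x\leadsto x_G(L,\infty)$. It contains $K$.

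A nonempty totally ordered subset of $\mathcal S$ converges, in the Hausdorff metric, to the closure $L$ of its union. Then $\tau(L)=\infty$ by local constancy. If $X\in x_G(L,\infty)$, local constancy of its type function gives $X\in x_G(L',\infty)\subseteq x$ for some member $L'$ of the subset. So $L\in\mathcal S$.

By Zorn's lemma, $\mathcal S$ has a maximal element $K'$. It is not conjugate to $H$, since $\tau(H)<\infty$. Lemma 6.3 gives $L\supsetneq K'$ with
$$x\leadsto x_G(L,k)\leadsto x_G(L,\infty),$$
where $L/K'$ is a product of circles and cyclic $p$-groups. The inequalities force $\tau(L)=\infty$. So $L\in\mathcal S$, contradicting maximality. ∎

**Example 6.4.** Let $G=O(2)$ and $p=2$. Let $D$ be a finite subgroup containing a reflection. Its normalizer is again finite and contains a reflection, so no finite subnormal chain leads from $D$ to $O(2)$. By Theorem B(a), for every finite $n$ there is a finite 2-local $O(2)$-spectrum $X$ with
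$$K(n)_*\Phi^DX=0\qquad\text{and}\qquad H_*(\Phi^{O(2)}X;\mathbb Q)\ne0 .$$

## References

[Ba05] P. Balmer, *The spectrum of prime ideals in tensor triangulated categories*, J. Reine Angew. Math. 588 (2005).

[Ba10] P. Balmer, *Spectra, spectra, spectra – tensor triangular spectra versus Zariski spectra of endomorphism rings*, Algebr. Geom. Topol. 10 (2010).

[Ba20a] P. Balmer, *Nilpotence theorems via homological residue fields*, Tunis. J. Math. 2 (2020).

[Ba20b] P. Balmer, *Homological support of big objects in tensor-triangulated categories*, J. Éc. polytech. Math. 7 (2020).

[BS] P. Balmer, B. Sanders, *The Tate Intermediate Value Theorem*, arXiv preprint (2025), version dated 30 November 2026.

[BS17] P. Balmer, B. Sanders, *The spectrum of the equivariant stable homotopy category of a finite group*, Invent. Math. 208 (2017).

[BGH] T. Barthel, J. P. C. Greenlees, M. Hausmann, *On the Balmer spectrum for compact Lie groups*, Compos. Math. 156 (2020); arXiv:1810.04698.

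[B+] T. Barthel, M. Hausmann, N. Naumann, T. Nikolaus, J. Noel, N. Stapleton, *The Balmer spectrum of the equivariant homotopy category of a finite abelian group*, Invent. Math. 216 (2019).

[Be] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, Math. Surveys Monogr. 33, AMS, 1990.

[Bu] R. Burklund, *Multiplicative structures on Moore spectra*, arXiv:2203.14787.

[BHLM] R. Burklund, M. Hausmann, I. Levy, L. Meier, *Periodicity in G-spectra*, arXiv:2612.04707.

[Ca] G. Carlsson, *Equivariant stable homotopy and Segal's Burnside ring conjecture*, Ann. of Math. 120 (1984).

[HS] M. Hopkins, J. Smith, *Nilpotence and stable homotopy theory II*, Ann. of Math. 148 (1998).

[HoSt] M. Hovey, N. Strickland, *Morava K-theories and localisation*, Mem. Amer. Math. Soc. 139 (1999), no. 666.

[KL] N. Kuhn, C. Lloyd, *Chromatic fixed point theory and the Balmer spectrum for extraspecial 2-groups*, Amer. J. Math. 146 (2024); arXiv:2008.00330.

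[Lu] J. Lurie, *Higher Algebra*, 2017.

[MNN17] A. Mathew, N. Naumann, J. Noel, *Nilpotence and descent in equivariant stable homotopy theory*, Adv. Math. 305 (2017).

[MNN19] A. Mathew, N. Naumann, J. Noel, *Derived induction and restriction theory*, Geom. Topol. 23 (2019).

[OAI] OpenAI, *Cyclic length and chromatic fixed-point loss*, preprint dated 24 September 2026, github.com/openai/math.

[Ra] D. Ravenel, *Nilpotence and periodicity in stable homotopy theory*, Ann. of Math. Stud. 128, Princeton, 1992.
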